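\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\lab}{\mathrm{lab}}
\newcommand{\tok}{\mathrm{tok}}
\newcommand{\polylog}{\mathrm{polylog}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{clm}[lem]{Claim}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{fact}{Fact}

\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Regular Graphs of High Girth with Small Euclidean Distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph of large girth $g$ whose degrees are at least $3$ cannot be embedded faithfully in Euclidean space. How large does the distortion have to be? Linial, London and Rabinovich conjectured in 1995 that the answer is $\Omega(g)$, and Linial, Magen and Naor proved a lower bound of $\Omega(\sqrt g)$. We show that the conjecture fails by a {\em polynomial} factor, already for cubic graphs.
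\begin{itemize}
\item There is an absolute constant $c>0$ such that for every $k\ge3$ there are arbitrarily large $k$-regular $n$-vertex graphs of girth $g=\Theta(\log n)$ and Euclidean distortion $O(g^{1-c})$.
\item The main step is a construction of graphs of logarithmic girth with a Lipschitz map into Hilbert space that keeps all distant pairs of vertices $g^{\Omega(1)}$ apart. It combines a high-girth graph whose edges can be followed by inspecting few bits of a vertex, a reversible form of memory checking, and a linear sketch of polynomial size in which every light vector is the sketch of a small set.
\end{itemize}
\end{abstract}

\section{Introduction}

The {\em Euclidean distortion} $c_2(G)$ of a connected graph $G$ is the least $D$ for which there is a map $f$ from $V(G)$ to a Hilbert space with $d_G(u,v)/D\le\|f(u)-f(v)\|\le d_G(u,v)$ for all $u,v$. A basic problem on finite metric spaces is to understand which properties of $G$ force $c_2(G)$ to be large. One such property is expansion, and another is high girth. Linial, London and Rabinovich~\cite{LLR95} conjectured that $c_2(G)=\Omega(g)$ whenever $G$ has girth $g$ and minimum degree at least $3$. This would be best possible, since Bourgain's theorem~\cite{Bou85} gives $c_2(G)=O(\log n)$ for every $n$-vertex graph, and there are regular graphs of girth $\Omega(\log n)$. Linial, Magen and Naor~\cite{LMN02} proved that $c_2(G)=\Omega(\sqrt g)$ for $k$-regular graphs with $k\ge3$. The gap between $\sqrt g$ and $g$ is Open Problem~1 in Linial's survey~\cite{Lin02}, and we know of no improvement of either bound in the literature.

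It is easy to say what would suffice for a counterexample. Suppose that $G$ has diameter $O(g)$, and that some $1$-Lipschitz map into Hilbert space sends every two vertices at distance more than $L$ to points at distance at least $R$. After adding a private coordinate for each vertex, we get $c_2(G)=O(L+g/R)$. So a single scale of distances is all that matters. The difficulty is to separate {\em every} distant pair in a graph that has only $2^{O(g)}$ vertices. In an expander, for instance, a typical pair is mapped to points at distance $O(1)$.

We show that one can take both $L$ and $R$ to be small powers of $g$.

\begin{thm}[{\bf Informal Statement}]\label{thm:informal}
For every $k\ge3$ there are $k$-regular graphs of arbitrarily large girth $g$ and diameter $O(g)$ whose Euclidean distortion is $g^{1-\Omega(1)}$.
\end{thm}

The formal version is Theorem~\ref{thm:main}. It disproves the conjecture of~\cite{LLR95}, and it also rules out every lower bound of the form $g^{1-o(1)}$, even for regular graphs of fixed degree. Since the diameter is $O(g)$, the girth is logarithmic in the number of vertices $n$, and the distortion is $(\log n)^{1-\Omega(1)}$. We do not determine the correct exponent. In particular, we do not know whether cubic graphs can attain the bound of~\cite{LMN02}.

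\subsection{Related work}

We first discuss the results closest to Theorem~\ref{thm:informal}, and then the origins of the tools in its proof.

\subsubsection{Embeddings of high-girth graphs}
The lower bound of~\cite{LMN02} was extended to graphs of average degree bounded away from $2$ by Bartal, Linial, Mendel and Naor~\cite{BLMN05}. In the other direction, Arzhantseva, Guentner and \v{S}pakula~\cite{AGS12} constructed regular graphs of unbounded girth that embed coarsely into Hilbert space, and Ostrovskii~\cite{Ost12} constructed such graphs that embed into $\ell_1$ with bounded distortion. Both use the $\Z_2$-homology cover, whose vertices remember the parity of the number of times each edge of a base graph was crossed. The diameter of this cover is exponential in its girth, so it gives no useful bound on $c_2$. The last cover in our construction is a compressed version of it.

Moshkovitz and Shapira~\cite{MS18} showed that sparse subgraphs of the hypercube can have logarithmic girth although all their subgraphs expand poorly. Such graphs come with a natural Lipschitz map into Hilbert space. However, two vertices may be adjacent in the cube and far apart in the subgraph. Most of our work goes into eliminating pairs of this kind.

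\subsubsection{Locally testable codes}
Our sketch is essentially a locally testable code of very high rate. Gopalan, Vadhan and Zhou~\cite{GVZ14} related such codes to $\ell_1$-embeddings of Cayley graphs. The standard example is the Reed--Muller code, analyzed in~\cite{BKSSZ10} and used for the short code of~\cite{BGH15}. Its redundancy is quasi-polynomial in our range of parameters, while we need a polynomial bound. We use threefold tensor products, as in Ben-Sasson and Sudan~\cite{BS06} and Viderman~\cite{Vid15}, and recursion in the manner of proof composition~\cite{AS98}. Sparse linear combinations of local views appear in the work of Dinur, Kindler, Raz and Safra~\cite{DKRS03}. The algebraic ingredient is the lossless expander of Kalev and Ta-Shma~\cite{KT22}.

\subsubsection{Data structures}
The idea of checking a memory by matching each read with a write is due to Blum, Evans, Gemmell, Kannan and Naor~\cite{BEGKN94}, and the tree that we place above the memory is modeled on Merkle's~\cite{Mer87}. We need a version that is reversible and makes no errors. We also use Siegel's method~\cite{Sie04} for evaluating highly independent hash functions with few table lookups.

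\subsection{Organization}

Section~\ref{sec:prel} fixes notation and proves the form of the Kalev--Ta-Shma theorem that we need. Section~\ref{sec:sketch} constructs the sketch (Theorem~\ref{thm:sketch}). Section~\ref{sec:local} is independent of it, and constructs a graph of logarithmic girth whose vertices are long strings, in which a step along an edge reads and changes few bits (Theorem~\ref{thm:local}).

Section~\ref{sec:embed} combines the two. We describe each step by a small set of ``tiles'', in such a way that a few tiles fit together only if they describe an actual walk. We then pass to the cover that remembers the sketch of the tiles used so far. Two vertices of this cover that are close in Hamming distance differ by a few tiles, and so are joined by a short walk. A final rewiring reduces the diameter.

The constant $c$ that comes out of the proof is very small, and we have not computed it. Logarithms are to base $2$.

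\section{Preliminaries}\label{sec:prel}

We treat finite sets as vectors over $\F_2$, so that $z+z'$ is the symmetric difference. For a function $\varphi$, we write $\varphi(z)$ for the image of $z$, and $\varphi_*z$ for the set of values taken an odd number of times on $z$. The operation $\varphi_*$ is additive and respects composition. At most $2(|z|-|\varphi(z)|)$ elements of $z$ share their value with another element, and hence
\begin{equation}\label{eq:odd}
2|\varphi(z)|-|z|\le|\varphi_*z|\le|z| .
\end{equation}

The {\em Schreier graph} of permutations $a_1,\dots,a_r$ of a set $\Omega$, which we call generators, has an edge $(x,a)$ from $x$ to $a(x)$ for each $x\in\Omega$ and each generator $a$. Walks may cross edges in either direction, so the graph is $2r$-regular. A walk is {\em reduced} if no step is immediately undone, and the {\em girth} is the least length of a nonempty closed reduced walk. A Schreier graph {\em covers} another if there is a map from the first to the second that commutes with the generators. Passing to a cover does not decrease the girth.

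Circuits are Boolean, with fan-in two, and their size is the number of wires, including inputs and outputs.

Let $p$ be a prime, let $\F=\F_p$, and let $U_n\cong\F^n$ be the space of polynomials of degree less than $n$. Given $s$, define for $y\in\F$ the linear map
$$\pi_y:U_n\to\F^s,\qquad \pi_y(f)=\big(f(y),f'(y),\dots,f^{(s-1)}(y)\big).$$
The next lemma is a variant of the main result of~\cite{KT22}, and the proof follows theirs. We include it because we use only some of the points of $\F$.

\begin{lem}\label{lem:KT}
Let $n,\Delta\le p$, and let $K,h$ be positive integers with $h^s>\Delta K$ and $shn<\Delta$. For every $z\subseteq U_n$ with $|z|\le K$ there are sets $B(f)\subseteq[\Delta]$, $f\in z$, each of size at most $shn$, such that for every $y\in[\Delta]$ the map $\pi_y$ is injective on $\{f\in z: y\notin B(f)\}$.
\end{lem}

\begin{proof}
For $Q\in\F[Z_0,\dots,Z_{s-1}]$ write $Q[f]=Q(f,f',\dots,f^{(s-1)})$. Since $h^s>\Delta K$, there is a nonzero $Q_0$ with all individual degrees less than $h$ that vanishes at $\pi_y(f)$ for all $f\in z$ and $y\in[\Delta]$. For $f\in z$, the polynomial $Q_0[f]$ has $\Delta$ roots and degree at most $shn$, so it is zero. As long as $Q_j$ is not constant, let $Q_{j+1}$ be its derivative with respect to the last variable that appears in it. As $h<p$, the process ends with a nonzero constant. Let $j(f)$ be the least $j$ with $Q_{j+1}[f]\ne0$, and let $B(f)$ be the set of roots of $Q_{j(f)+1}[f]$ in $[\Delta]$.

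Suppose that $f_1\ne f_2$, that $y\notin B(f_1)\cup B(f_2)$, and that $\pi_y(f_1)=\pi_y(f_2)$. Then $Q_j[f_1](y)=Q_j[f_2](y)$ for all $j$, which forces $j(f_1)=j(f_2)$. Call this index $j$, and let $Z_i$ be the last variable in $Q_j$. We have
$$0=Q_j[f_1]-Q_j[f_2]=\sum_{l\le i}A_l\cdot(f_1-f_2)^{(l)}$$
for some polynomials $A_l$ with $A_i(y)=Q_{j+1}[f_1](y)\neq0$. The polynomial $f_1-f_2$ vanishes at $y$ to some order $e$ with $s\le e<p$. So the term $l=i$ vanishes to order exactly $e-i$, and all the other terms vanish to a higher order. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:KT}
Let $n\ge5$, $2\le s\le n$ and $\Lambda\ge1$ be integers, and suppose that $\Delta=\lceil n^{16}\Lambda^{2/s}\rceil\le p$. If $\dim W\le n^2$ and $z\subseteq U_n\otimes W$ has at most $6\Lambda$ elements, then
$$\sum_{y\in[\Delta]}|(\pi_y\otimes I)(z)|\ge(1-n^{-2})\Delta|z|
\qquad\text{and}\qquad
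\sum_{y\in[\Delta]}|(\pi_y\otimes I)_*z|\ge\Delta|z|/2 .$$
\end{cor}

\begin{proof}
An element of $z$ is a tuple of at most $n^2$ polynomials. Apply Lemma~\ref{lem:KT} to the set of all these polynomials, with $K=6\Lambda n^2$ and
$h=\lfloor(\Delta K)^{1/s}\rfloor+1\le5n\sqrt\Delta\,\Lambda^{1/s}\le5\Delta/n^7$.
Each tuple has at most $n^2\cdot shn\le\Delta/n^2$ points $y$ that lie in $B(f)$ for one of its entries $f$. The map $\pi_y\otimes I$ is injective on the tuples for which $y$ is not such a point. This gives the first inequality, and the second follows from~(\ref{eq:odd}).
\end{proof}

\section{A sketch for sets of tiles}\label{sec:sketch}

\begin{defn}
A {\em tile system of complexity $m$} is a set $X$ of binary strings, called {\em tiles}, that is recognized by a circuit of size at most $m$. On a tile $x$ the circuit also outputs five strings of a common length, and the nonzero ones are the {\em ports} of $x$. For $z\subseteq X$, we denote by $\partial z$ the set of strings that occur an odd number of times as ports of tiles in $z$.
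\end{defn}

A {\em weighted Hamming norm} on $\F_2^M$ assigns positive weights to the coordinates, and $\|y\|$ is the total weight of the support of $y$. The goal of this section is the following theorem. Note that the set $z$ in it may be arbitrarily large.

\begin{thm}\label{thm:sketch}
For every tile system $X$ of complexity $m\ge2$ there are $M\le m^{O(1)}$, a weighted Hamming norm on $\F_2^M$, and an additive map $\sigma$ from subsets of $X$ to $\F_2^M$, such that:
\begin{enumerate}
\item $\|\sigma(\{x\})\|\le2$ for every tile $x$.
\item If $\|\sigma(z)\|\le m$ and $|\partial z|\le m$, then there is $z'\subseteq X$ with $\sigma(z')=\sigma(z)$, $\partial z'=\partial z$ and $|z'|\le2\|\sigma(z)\|$.
\end{enumerate}
\end{thm}

All implicit constants in this section are absolute.

\subsection{Schemes}

We first treat subsets of a vector space. Fix an integer $\Lambda$ and a prime field $\F=\F_p$. For a list $\cW$ of maps, put $|z|_\cW=\sum_{\omega\in\cW}|\omega_*z|$, and write $z\equiv_\cW z'$ if $\omega_*z=\omega_*z'$ for all $\omega\in\cW$.

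\begin{defn}\label{def:scheme}
A {\em scheme} on $\F^m$ is a pair $(\cI,\cW)$ of lists of linear maps with domain $\F^m$, such that for all $z\subseteq\F^m$:
\begin{enumerate}
\item If $|z|\le2\Lambda$ and $z\equiv_\cI\emptyset$, then $z=\emptyset$.
\item For all $\omega\in\cI$ and $i\in[m]$, the map $x\mapsto(x_i,\omega(x))$ factors through a member of $\cW$.
\item If $|z|_\cW\le\Lambda$, then there is a set $\widehat z\equiv_\cW z$ with $|\widehat z|\le|z|_\cW$.
\end{enumerate}
Its {\em size} is $|\cW|$, and its {\em width} is the largest dimension of the target of a member of $\cW$.
\end{defn}

By~(i) and~(ii), $\widehat z$ is the only set of size at most $\Lambda$ that is $\cI$-equivalent to $z$.

\begin{lem}\label{lem:scheme}
For every $m\ge2$ there is $m'$, with $\max\{m,11\}\le m'\le m^{O(1)}$, such that for every $\Lambda$ and every prime $p\ge2(m')^{16}\Lambda$ there is a scheme on $\F^{m'}$ of width $O(1)$ and size at most $m^{O(1)}\Lambda^{1/4}$.
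\end{lem}

We need two claims. The first says that the operation $z\mapsto\widehat z$ commutes with linear maps.

\begin{clm}\label{clm:commute}
Let $(\cI,\cW)$ be a scheme on $\F^m$, and let $\Phi$ be a nonempty list of linear maps $\F^m\to\F^m$. There is a list $\Phi^+$ of $O(m^2|\Phi|)$ such maps, containing $\Phi$ and the identity, with the following property. If $|\varphi_*z|_\cW\le\Lambda$ for all $\varphi\in\Phi^+$, then $\widehat{\varphi_*z}=\varphi_*\widehat z$ for all $\varphi\in\Phi^+$.
\end{clm}

\begin{proof}
By Gaussian elimination, each member of $\Phi$ is a composition $E_t\cdots E_1$ of $O(m^2)$ maps of the form $E(x)=x+\alpha x_ie_j$, where $i=j$ is allowed. Let $\Phi^+$ consist of all the partial compositions $E_l\cdots E_1$, $0\le l\le t$. We use induction on $l$, the case $l=0$ being trivial. Suppose that $\varphi_*z\equiv_\cW\varphi_*\widehat z$, and let $E$ be the next factor. For $\omega\in\cI$ we have $\omega(E(x))=\omega(x)+\alpha x_i\omega(e_j)$, so $\omega E$ factors through a member of $\cW$. Therefore $(E\varphi)_*z\equiv_\cI(E\varphi)_*\widehat z$. The latter set has size at most $\Lambda$, so it is $\widehat{(E\varphi)_*z}$.
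\end{proof}

For the second claim, let $s\ge6$, $n=s^4$ and $\Delta=\lceil n^{16}\Lambda^{2/s}\rceil\le p$, and put $V=U_n\otimes U_n\otimes U_n$. A {\em plane} is one of the $3\Delta$ maps
$$P_{1,y}=\pi_y\otimes I\otimes I,\qquad P_{2,y}=I\otimes\pi_y\otimes I,\qquad P_{3,y}=I\otimes I\otimes\pi_y\qquad(y\in[\Delta]).$$
Similarly, a {\em line} applies maps $\pi_y$ in two of the three factors, and a {\em point} applies them in all three. Two planes of different directions share one line, and each point lies in three planes. An element of the target of a plane has an obvious {\em restriction} to each line and each point of that plane.

\begin{clm}\label{clm:glue}
For each plane $P$ let $z_P$ be a subset of its target, and suppose that $N=\sum_P|z_P|\le\Lambda$. Suppose also that whenever $P$ and $P'$ share a line, the restrictions of $z_P$ and $z_{P'}$ to it agree modulo~$2$. Then there is $z\subseteq V$ with $|z|\le N$ and $P_*z=z_P$ for all $P$.
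\end{clm}

\begin{proof}
Assume that $N>0$. We will find $x\in V$ such that $P(x)\in z_P$ for at least $1.8\Delta$ planes. Replacing every $z_P$ by $z_P+\{P(x)\}$ then preserves the hypothesis and decreases $N$, so the claim follows by induction.

Consider the $N\Delta^2$ triples consisting of a plane $P$, an element $f\in z_P$ and a point of $P$. Two applications of Corollary~\ref{cor:KT} show that the number of distinct restrictions of elements of $z_P$, summed over the points of $P$, is at least $(1-2n^{-2})\Delta^2|z_P|$. So in at most $4n^{-2}N\Delta^2$ triples does $f$ share its restriction with another element of $z_P$.

Given a triple, let $c_1,c_2,c_3$ count the elements that have the same restriction as $f$ in each of the three planes through the point. Call the triple {\em clean} if $c_1=c_2=c_3=1$. The numbers $c_i$ have the same parity, so in any other case $c_1+c_2+c_3\le2\sum_{c_i\ge2}c_i$. Hence at most $8n^{-2}N\Delta^2$ triples are not clean. Fix $P$ and $f\in z_P$ for which at most $8n^{-2}\Delta^2$ points are not clean. By symmetry we may assume that $P$ has direction $1$, so that its points are indexed by pairs $(y_2,y_3)$.

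A clean pair $(y_2,y_3)$ singles out elements $f_2\in z_{P_{2,y_2}}$ and $f_3\in z_{P_{3,y_3}}$. Any two of $f,f_2,f_3$ agree on their whole common line. Indeed, the restriction of one of them to the line occurs exactly once in its own plane. It therefore occurs in the other plane as well, where only one element has the right restriction to the point. It follows that $f_2$ is the only element of $z_{P_{2,y_2}}$ that agrees with $f$ on their common line. Thus $f_2=f_2(y_2)$ does not depend on $y_3$, and likewise $f_3=f_3(y_3)$.

Let $Y_2$ be the set of those $y_2$ that lie in at most $\Delta/(10n)$ pairs that are not clean. Then $|Y_2|\ge(1-80/n)\Delta\ge0.9\Delta$. Choose $A\subseteq Y_2$ of size $n/s$. By Hermite interpolation, any $n/s$ of the maps $\pi_y$ together give an isomorphism from $U_n$ onto $\F^n$. So there is $x\in V$ with $P_{2,y}(x)=f_2(y)$ for all $y\in A$. Let $Y_3$ be the set of those $y_3$ that form a clean pair with every $y\in A$, so that $|Y_3|\ge0.9\Delta$. For $y_3\in Y_3$, the elements $f_3(y_3)$ and $P_{3,y_3}(x)$ agree on $n/s$ parallel lines, and so they are equal. Finally, each $y_2\in Y_2$ forms a clean pair with at least $n/s$ members of $Y_3$, so $f_2(y_2)=P_{2,y_2}(x)$ for the same reason.
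\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scheme}]
Let $(\cI,\cW)$ be a scheme on $\F^d$, and let $s,n,\Delta$ be as above, with $(s+1)n^2\le d$. We first construct a scheme on $V\cong\F^{n^3}$ that has the same width and has size at most $(d\Delta)^{O(1)}|\cW|$.

For $i\in[n]$ and $y\in[\Delta]$, let $\rho_{i,y}(f)$ consist of the $i$-th coefficient of $f$ followed by $\pi_y(f)$, and put $R_{i,y}=\rho_{i,y}\otimes I\otimes I$. Let $\cP$ consist of the planes and the maps $R_{i,y}$. The targets of all the maps below have dimension at most $d$, and we pad them with zeros so that they lie in $\F^d$. Let $\Phi$ consist of the following maps, extended linearly to $\F^d$:
\begin{itemize}
\item[(a)] the coordinate projections onto the targets of the members of $\cP$;
\item[(b)] the restrictions from planes to lines;
\item[(c)] the maps taking $R_{i,y}(x)$, and those taking $P_{2,y'}(x)$, to $(\rho_{i,y}\otimes\pi_{y'}\otimes I)(x)$;
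\item[(d)] for each coordinate $(i,j,l)$ of $V$, the map taking $R_{i,y}(x)$ to $(x_{ijl},P_{1,y}(x))$.
\end{itemize}
Define
$$\cI'=\big(x\mapsto\omega(0,P_{1,y}(x))\big)_{\omega\in\cI,\ y\in[\Delta]},\qquad
\cW'=(\omega\varphi P)_{\omega\in\cW,\ \varphi\in\Phi^+,\ P\in\cP}.$$
The size and width are as stated, and we now check Definition~\ref{def:scheme}. If $0<|z|\le2\Lambda$, then $(P_{1,y})_*z\ne\emptyset$ for some $y$ by Corollary~\ref{cor:KT}, and this gives~(i). For~(ii), put $u=(x_{ijl},P_{1,y}(x))$. By linearity, $(x_{ijl},\omega(0,P_{1,y}(x)))$ is a function of $(u_1,\omega(u))$, and by~(d) it therefore factors through a member of $\cW'$.

For~(iii), suppose that $|z|_{\cW'}\le\Lambda$, and put $z_P=\widehat{P_*z}$ for $P\in\cP$. Then $\sum_P|z_P|\le|z|_{\cW'}$, and Claim~\ref{clm:commute} gives
\begin{equation}\label{eq:commute}
\varphi_*z_P=\widehat{(\varphi P)_*z}\qquad(\varphi\in\Phi^+,\ P\in\cP).
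\end{equation}
The right-hand side depends only on the composition $\varphi P$. So by~(a) the set $z_P$ lies in the target of $P$, and by~(b) the sets belonging to planes satisfy the hypothesis of Claim~\ref{clm:glue}. We obtain $z'\subseteq V$ with $|z'|\le|z|_{\cW'}$ and $P_*z'=z_P$ for every plane. Now let $R=R_{i,y}$, and let $\varphi R=\varphi'P_{2,y'}$ be as in~(c). Then
$$\varphi_*z_R=\varphi'_*z_{P_{2,y'}}=(\varphi'P_{2,y'})_*z'=\varphi_*R_*z'.$$
This holds for all $y'$, so Corollary~\ref{cor:KT} shows that $z_R+R_*z'$ is empty. Thus $P_*z'=z_P$ for all $P\in\cP$, and~(\ref{eq:commute}) gives $z'\equiv_{\cW'}z$.

We now iterate. Let $s_0$ be a large constant, and put $s_{j+1}=\lfloor s_j^{6/5}\rfloor\ge s_j^{1.1}$ and $d_j=s_j^{12}$. On $\F^{d_0}$, let both $\cI$ and $\cW$ consist of the identity alone. Since $(s_{j+1}+1)s_{j+1}^8\le d_j$, the step above with $s=s_{j+1}$ leads from $\F^{d_j}$ to $\F^{d_{j+1}}$. It multiplies the size by at most $(d_j\Lambda^{1/s_{j+1}})^C$, where $C$ does not depend on $s_0$. Choose $s_0$ so that $\sum_jC/s_j\le1/4$, and let $m'$ be the first $d_j$ that is at least $m$. The numbers $\log d_j$ grow geometrically, so $m'$ and the product of the earlier $d_j$ are both $m^{O(1)}$. The assumption on $p$ ensures that $\Delta\le p$ in every step.
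\end{proof}

\subsection{The sketch}

\begin{proof}[Proof of Theorem~\ref{thm:sketch}]
Take $m'$ and a scheme $(\cI,\cW)$ from Lemma~\ref{lem:scheme}, where $\Lambda$ will be fixed shortly and $p$ is the least admissible prime. Identify a tile with the vector of values on all the wires of the circuit, padded with zeros. Then $X\subseteq\F^{m'}$ is defined by $O(m')$ constraints, each on at most three coordinates, and the five outputs are given by linear maps $\varphi_1,\dots,\varphi_5:\F^{m'}\to\F^{m'}$.

Let $\pi_y$, $y\in[\Delta]$, be the maps of Corollary~\ref{cor:KT} for $n=m'$ and $s=8$. Let $\Psi$ be the list of all the maps
$$\pi_y,\qquad\pi_y\varphi_i,\qquad x\mapsto(x|_A,\pi_y(x)),$$
where $A$ ranges over the supports of the constraints. Their targets have dimension at most $11$, so after padding we may form $\Psi^+$. Let $\cD$ consist of the members of $\Psi$ and of all the maps $\omega\psi$ with $\omega\in\cW$ and $\psi\in\Psi^+$. Then $|\cD|\le m^{O(1)}\Lambda^{1/2}$, so we can fix $\Lambda=m^{O(1)}$ with $m|\cD|<\Lambda$. For $z\subseteq\F^{m'}$ define
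$$\sigma(z)=(\omega_*z)_{\omega\in\cD},\qquad
\|\sigma(z)\|=\frac{|z|_\cD}{|\cD|}+\frac1\Delta\sum_{y\in[\Delta]}|(\pi_y)_*z| ,$$
where each set $\omega_*z$ is written as an indicator vector. This is a weighted Hamming norm on $M\le|\cD|\,p^{O(1)}=m^{O(1)}$ coordinates, and item~(i) is immediate.

Let $z\subseteq X$ be as in item~(ii). Then $|z|_\cD\le\Lambda$, and we take $z'=\widehat z$. By Claim~\ref{clm:commute}, $\psi_*z'\equiv_\cW\psi_*z$ for every $\psi\in\Psi^+$. If $\psi\in\Psi$, then both of these sets have size at most $\Lambda$, so they are equal. Hence $\sigma(z')=\sigma(z)$.

The remaining assertions follow from Corollary~\ref{cor:KT}. First, it gives $|z'|\le2\|\sigma(z')\|$. Second, suppose that $x\in z'$ violates a constraint with support $A$, and let $z''$ be the set of elements of $z'$ that agree with $x$ on $A$. No element of $z$ agrees with $x$ on $A$, so $(\pi_y)_*z''=\emptyset$ for all $y$, which is impossible. Thus $z'\subseteq X$. Third, $\sum_i(\varphi_i)_*z$ equals $\partial z$, except possibly for the zero vector. So the set $\sum_i(\varphi_i)_*(z+z')$ has at most $m+1+5\Lambda\le6\Lambda$ elements. Every $(\pi_y)_*$ annihilates it, so it is empty, and $\partial z'=\partial z$.
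\end{proof}

\section{A high-girth graph with local moves}\label{sec:local}

\begin{defn}
A permutation $a$ of a set $\Omega\subseteq\{0,1\}^S$ is {\em $w$-local} if there is a circuit of size at most $w$ that, for every $x\in\Omega$, outputs the list of positions in which $a(x)$ differs from $x$, and there is such a circuit for $a^{-1}$ as well. The circuits access $x$ through {\em query gates}, which receive a position in binary and return the bit of $x$ in that position.
\end{defn}

\begin{thm}\label{thm:local}
Fix $r\ge2$ and $\eps>0$. For all large $g$ there are $S\le g^{1+\eps}$, a set $\Omega\subseteq\{0,1\}^S$ of size $2^{O(g)}$, and $g^\eps$-local permutations $a_1,\dots,a_r$ of $\Omega$ whose Schreier graph has girth at least $g$.
\end{thm}

The graph is the top of a tower of random abelian covers. For the sake of locality, the way in which an edge is lifted may depend only on a short label of that edge, so we have to ensure that labels rarely repeat along a walk. Throughout the section, $q=\lceil\log^3g\rceil$.

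\subsection{Two data structures}

The first claim is Siegel's construction~\cite{Sie04}, applied to the expander of Lemma~\ref{lem:KT}.

\begin{clm}\label{clm:hash}
Let $\lambda\le\polylog(g)$ and $K=O(g)$, and let $A$ be a finite abelian group. There is a random function $\{0,1\}^\lambda\to A$ whose values at any $K$ strings are independent and uniform, and which is determined by a table of at most $g^{1+\eps/2}$ elements of $A$. Each value is the sum of at most $g^{\eps/2}$ entries, and the position of each of them is computable by a circuit of size $\polylog(g)$.
\end{clm}

\begin{proof}
Let $s=\lceil6/\eps\rceil+1$, and let $p$ be the least prime above $(4s\lambda)^2K^{1/(s-1)}$. View strings as elements of $U_\lambda$. Fill a table $T$ of size $p^{s+1}$ uniformly at random, and map $f$ to $\sum_{y\in\F_p}T[y,\pi_y(f)]$. Lemma~\ref{lem:KT} applies with $\Delta=p$ and $h=\lfloor(pK)^{1/s}\rfloor+1$, and $sh\lambda<p/2$. So a nonempty set $z$ of at most $K$ strings reads more than $p|z|/2$ distinct entries, and one of these is read by a single string. The value at that string is uniform given the other values, and the claim follows by induction on $|z|$.
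\end{proof}

The second claim is the usual device of subsampling at all densities.

\begin{clm}\label{clm:forms}
For $n=O(g)$ there are lists $\cC_0,\dots,\cC_{\lceil\log n\rceil}$ of linear forms on $\F_3^n$, with $|\cC_j|=2^jq$, such that each coordinate appears in at most $2q$ forms of each list, and for each $x\ne0$ at least a tenth of the forms in some list are nonzero at $x$.
\end{clm}

\begin{proof}
Let each form in $\cC_j$ be the sum of a random set of coordinates, each taken with probability $2^{-j}$. The first property holds with high probability by Chernoff's bound. If the support of $x$ has size in $(2^{j-1},2^j]$, then a form in $\cC_j$ meets it in exactly one coordinate with probability at least $1/(2e)>0.18$. So the second property fails for $x$ with probability $\exp(-\Omega(2^jq))$, while there are at most $(3n)^{2^j}$ such vectors $x$.
\end{proof}

\subsection{The tower of covers}

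\begin{proof}[Proof of Theorem~\ref{thm:local}]
Put $g_i=(5/2)^i$, and let $t$ be the least index with $g_t\ge g$. Let $\ell_i$ be the least power of $2$ that is at least $g_{i+1}$, so that $\ell_i<5g_i$ and $\ell_{i+1}/\ell_i\in\{2,4\}$. Define
$$n_0=0,\qquad N_i=n_i+2r\ell_i,\qquad n_{i+1}=n_i+N_i .$$
Since $5/2>2$, both $n_i$ and $N_i$ are $O(g_i)$. We construct Schreier graphs $G_i$ on $\F_3^{n_i}$, for $i\le t$, together with edge labels $\lab_i$ of length $\polylog(g)$, such that:
\begin{itemize}
\item[(A$_i$)] $G_i$ has girth at least $g_i$.
\item[(B$_i$)] From every reduced walk of length $\ell_i$ in $G_i$ one can discard at most $i\ell_i/(100t)$ steps, so that any two remaining steps with the same label cross the same edge.
\end{itemize}
The graph $G_0$ has one vertex, and each of its loops is labeled by its generator. All random functions below are taken from Claim~\ref{clm:hash}, with $K=\ell_t$.

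\smallskip\noindent{\em The next graph.}
Call $\alpha e_j$, where $\alpha\in\F_3$ and $j\in[N_i]$ are uniform, a random increment. Use a random function to assign to each label $q$ independent increments, and let $V_i$ map the label to their sum. Define $G_{i+1}$ by
$$a(x,x')=\big(a(x),\ x'+V_i(\lab_i(x,a))\big)\qquad(x\in\F_3^{n_i},\ x'\in\F_3^{N_i}).$$
If (A$_{i+1}$) fails, then some cyclically reduced closed walk in $G_i$ of length less than $2.5g_i$ lifts to a closed walk. Fix such a walk in $G_i$. Count the crossings of each edge with signs according to their direction, and modulo $3$.

At least $g_i/2$ edges have a nonzero count. This is clear if the walk goes around a single cycle, since it does so once or twice. Otherwise its edges contain two distinct cycles. These two and their symmetric difference have at least $g_i$ edges each, and no edge lies in all three. So the walk uses at least $1.5g_i$ edges, and it crosses at least $g_i/2$ of them exactly once.

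Extend the walk to length $\ell_i$ and apply (B$_i$), which discards at most $g_i/20$ steps. At most $g_i/20$ edges are crossed by a discarded step. The other edges have distinct labels, so at most $g_i/20$ of them share a label with a discarded step. Therefore at least $0.4g_i$ {\em labels} have a nonzero signed count. The total change in $x'$ along the walk is thus distributed as a sum of $T\ge0.4g_iq\ge N_i\ln N_i$ independent increments. Write $|\chi|$ for the size of the support of $\chi$. By Fourier inversion, the sum vanishes with probability
$$3^{-N_i}\sum_{\chi\in\F_3^{N_i}}\big(1-|\chi|/N_i\big)^T\le3^{-N_i}\big(1+2e^{-T/N_i}\big)^{N_i}\le8\cdot3^{-N_i}.$$
There are at most $3^{n_i}(2r)^{\ell_i}<3^{N_i}/8$ walks to consider, so we can fix $V_i$ for which (A$_{i+1}$) holds.

\smallskip\noindent{\em The next labels.}
Take the lists of Claim~\ref{clm:forms} for $n=n_t$, and pad shorter vectors with zeros. Use a new random function to assign to each label $q$ independent uniform forms from each list. Let $\lab_{i+1}((x,x'),a)$ consist of $\lab_i(x,a)$, followed by the values at $(x,x')$ of the forms assigned to $\lab_i(x,a)$. This adds $O(q\log g)$ bits to the label.

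Fix a reduced walk of length $\ell_{i+1}$ in $G_{i+1}$. Cut its projection to $G_i$ into at most four walks of length $\ell_i$, and discard steps from each as in (B$_i$). Divide the remaining steps into classes according to $\lab_i$. By (A$_i$), a reduced walk of length $\ell_i$ crosses an edge of $G_i$ at most five times, so each class has at most $20$ steps. Say that a class {\em fails} if it contains two distinct edges of $G_{i+1}$ with the same new label. Two distinct edges in one class have the same generator, and hence different initial vertices. So by Claim~\ref{clm:forms} a class fails with probability at most $200\cdot0.9^q$, independently of the other classes. As $t=O(\log g)$, the probability that more than $\ell_{i+1}/(2000t)$ classes fail is at most
$$2^{\ell_{i+1}}\,(200\cdot0.9^q)^{\ell_{i+1}/(2000t)}=2^{-\Omega(\ell_{i+1}\log^2g)}.$$
There are only $2^{O(\ell_{i+1})}$ walks, so we can fix a function for which this happens for none of them. Discarding the failing classes gives (B$_{i+1}$).

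\smallskip\noindent{\em The encoding.}
We encode a vertex $x$ of $G_t$ by a string that contains $x$ itself and, for each $i$, the values of all the forms at the prefix of $x$ of length $n_i$. The string also contains data that do not depend on $x$, namely the tables of the $2t$ functions and, for each coordinate, the list of the forms in which it appears. Its length is at most $g^{1+\eps/2}\polylog(g)$. Let $\Omega$ be the set of these strings, so that $|\Omega|=3^{n_t}$.

To apply a generator $a$, compute the labels $\lab_0,\dots,\lab_{t-1}$ in turn. Each takes one evaluation of a function and $\polylog(g)$ stored values of forms. The vectors $V_i(\lab_i)$ give the at most $tq$ coordinates of $x$ that change, and the stored lists give the values of forms that change with them. To apply $a^{-1}$, compute in the same way the labels of the edge $(a^{-1}(x),a)$. When $\lab_i$ is needed, we already know the few changes among the first $n_i$ coordinates, so we can correct the stored values that we read. Both circuits have size at most $g^{\eps/2}\polylog(g)\le g^\eps$.
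\end{proof}

\section{The embedding}\label{sec:embed}

We can now state Theorem~\ref{thm:informal} precisely.

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ such that the following holds. For every $k\ge3$ there is $C$ such that for every integer $g\ge C$ there is a connected $k$-regular graph $G$ of girth at least $g$ and diameter at most $Cg$ with
$$c_2(G)\le Cg^{1-c}.$$
\end{thm}

\subsection{Describing walks by tiles}

We use the standard construction of Cayley graphs without short cycles~\cite{Mar82}.

\begin{fact}\label{fact:free}
For all $b,L\ge1$ there are $\kappa=O(bL)$ and elements $\gamma_\xi\in\mathrm{SL}_2(\Z/2^\kappa\Z)$, $\xi\in\{0,1\}^b$, computable in time polynomial in $bL$, such that no nonempty reduced word of length at most $L$ in these elements and their inverses equals the identity.
\end{fact}

Indeed, $A=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $B=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ freely generate a free group~\cite{San47}, and hence so do the matrices $\gamma_\xi=B^\xi AB^{-\xi}$, $0\le\xi<2^b$. A word of length at most $L$ in them has entries of size $2^{O(bL)}$, so it stays nontrivial modulo $2^\kappa$.

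In the next lemma, $\Theta(P)$ denotes the sum of $\Theta(e)$ over the steps of a walk $P$, and the implicit constants are absolute.

\begin{lem}\label{lem:check}
Let $a_1,\dots,a_r$ be $w$-local permutations of $\Omega\subseteq\{0,1\}^S$ without fixed points, where $S\ge2$, and let $L\ge\max\{2,r,w,\log S\}$ be an integer. Then their Schreier graph has a cover $G'$ with at most $|\Omega|\cdot2^{O(S/L^2+L^4)}$ vertices for which the following holds. There are a tile system of complexity $L^{O(1)}$, a set of strings $\tok(u)$ for each vertex $u$, and a set $\Theta(e)$ of $O(w\log S)$ tiles for each edge $e$, such that:
\begin{enumerate}
\item If $e$ joins $u$ and $v$, then $\partial\Theta(e)=\tok(u)+\tok(v)$.
\item If $z$ is a set of at most $L$ tiles and $\partial z=\tok(u)+\tok(v)$, then $z=\Theta(P)$ for some walk $P$ from $u$ to $v$ of length at most $|z|$.
\end{enumerate}
\end{lem}

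\begin{proof}
{\em Transcripts.}
Given an edge $(x,a)$, run the circuit for $a$ on $x$ and the circuit for $a^{-1}$ on $a(x)$. The {\em transcript} $\tau(x,a)$ consists of the name of $a$ and the sorted list of all positions that are queried or output in these two runs, each with its {\em old bit}, from $x$, and its {\em new bit}, from $a(x)$. The list is nonempty and has at most $4w$ positions. We encode transcripts by strings of a fixed length $O(L^2)$.

Call a string of this format {\em valid} if it passes the following test. Run the circuit for $a$ on the old bits and the circuit for $a^{-1}$ on the new bits. Both runs must query only listed positions, both must output exactly the positions where the old and new bits differ, and each listed position must be queried or output. Every transcript is valid. Conversely, suppose that $\tau$ is valid and that its old bits agree with some $x\in\Omega$. Then the first run is the true run on $x$, so the new bits agree with $a(x)$, and the second run is the true one too. Hence $\tau=\tau(x,a)$. In the same way, if the new bits of $\tau$ agree with $x\in\Omega$, then $\tau=\tau(a^{-1}(x),a)$.

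\smallskip\noindent{\em The cover.}
Divide the positions into blocks of length $L^6$, padding with zeros so that the number of blocks is a power of $2$ and at least $2$. Make the blocks the leaves of a complete binary tree. We say that $\tau$ {\em touches} a node if it lists a position below that node. Let $\Gamma_0$ be the group of Fact~\ref{fact:free} with elements $\gamma_\tau$ indexed by strings of the length of a transcript. Let $\Gamma_1$ be the group with elements $\gamma_\xi$ indexed by the pairs $\xi=(\rho,\tau)$, where $\rho\in\Gamma_0$. Elements of both groups have $O(L^4)$ bits.

A vertex of $G'$ consists of a string $x\in\Omega$ and a {\em register} at each node of the tree. The register lies in $\Gamma_0$ at the root and in $\Gamma_1$ elsewhere. To apply $a$, put $\tau=\tau(x,a)$ and $\xi=(\rho,\tau)$, where $\rho$ is the root register. Replace $x$ by $a(x)$, multiply the root register on the right by $\gamma_\tau$, and multiply the register of every other touched node by $\gamma_\xi$. This is a permutation, so $G'$ is a cover, and it has the stated size.

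\smallskip\noindent{\em The tiles.}
A {\em $\nu$-token}, for a node $\nu$, consists of the name of $\nu$, a value for its register, and either values for the registers of its two children or, if $\nu$ is a leaf, a value for its block. A vertex $u$ determines a $\nu$-token $\tok_\nu(u)$ for each $\nu$. Let $\tok(u)$ be the set of these tokens.

A {\em $\nu$-tile} is a pair $(T,\xi)$, where $T$ is any $\nu$-token and $\xi=(\rho,\tau)$, with $\tau$ valid and touching $\nu$. If $\nu$ is the root, we require that its register in $T$ be $\rho$. If $\nu$ is a leaf, we require that the block in $T$ agree with the old bits of $\tau$. Let $T'$ be obtained from $T$ by multiplying its registers as above and, at a leaf, by writing the new bits. The ports of the tile are $T$, $T'$ and at most three {\em links}. There is one link $(\mu,\lambda,\xi)$ for each touched node $\mu$, other than the root, whose register appears in $T$, and $\lambda$ is the value of that register in $T$. With a suitable encoding by strings, this is a tile system of complexity $L^{O(1)}$.

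For an edge $e$ from $u$ to $v$ with pair $\xi$, let $\Theta(e)$ consist of the tiles $(\tok_\nu(u),\xi)$ for all touched nodes $\nu$. Each link occurs in exactly two of them, and the tokens of untouched nodes do not change. This proves item~(i).

\smallskip\noindent{\em Proof of item~(ii).}
We view a $\nu$-tile as an edge from $T$ to $T'$ that carries the letter $\xi$. Given the letter, each endpoint determines the tile, and at the root this holds even if only $\tau$ is given. So along a trail of at most $L$ such tiles, the register of $\nu$ is multiplied by a reduced word, and by Fact~\ref{fact:free} it never repeats a value. In particular, the $\nu$-tiles of $z$ form a forest. The set of vertices of odd degree in this forest is $\{\tok_\nu(u)\}+\{\tok_\nu(v)\}$. Hence the forest is a single path, possibly empty, from $\tok_\nu(u)$ to $\tok_\nu(v)$. Let $W_\nu$ be the word in the letters $\xi^{\pm1}$ that is read along it.

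We claim that each $W_\nu$ is obtained from $W_{\rm root}$ by keeping the letters that touch $\nu$. A letter $(\rho,\tau)$ of $W_{\rm root}$ names the edge of the Cayley graph of $\Gamma_0$ that the root register crosses. So no $\xi$ appears twice in $W_{\rm root}$, and all its subsequences are reduced words. Suppose that the claim holds for $\nu$. Let $\mu$ be a child of $\nu$, and let $W$ be the subsequence of $W_\nu$ formed by the letters that touch $\mu$. View a link $(\mu,\lambda,\xi)$ as the edge from $\lambda$ to $\lambda\gamma_\xi$ in the Cayley graph of $\Gamma_1$. The links of $\mu$ in the $\nu$-tiles of $z$ form the simple path that starts at the $\mu$-register of $u$ and spells $W$. Those in the $\mu$-tiles form the simple path that starts at the same element and spells $W_\mu$. Since $\partial z$ contains no links, the two paths have the same edges, and so $W_\mu=W$.

We finish by induction on $|z|$. If $z$ is empty, then $u=v$. Otherwise $W_{\rm root}$ is nonempty. Its first letter $\xi^{\pm1}$, where $\xi=(\rho,\tau)$, is also the first letter of $W_\nu$ for every node $\nu$ that $\tau$ touches. Let $x$ be the string of $u$, and let $a$ be the generator named in $\tau$. If the sign is positive, then $z$ contains the tiles $(\tok_\nu(u),\xi)$ for all these $\nu$. The tiles at the leaves show that the old bits of $\tau$ agree with $x$, so $\tau=\tau(x,a)$. The tile at the root shows that $\rho$ is the root register of $u$. Hence these tiles form $\Theta(e)$ for the edge $e=(u,a)$. If the sign is negative, then the first tiles end at the tokens of $u$. Now the new bits agree with $x$ and the root register of $u$ is $\rho\gamma_\tau$, so the first tiles form $\Theta(e)$ for $e=(a^{-1}(u),a)$. In both cases we remove $\Theta(e)$ from $z$, replace $u$ by the other end of $e$, and apply the induction hypothesis.
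\end{proof}

\subsection{Separating distant pairs}

\begin{lem}\label{lem:scale}
There is an absolute constant $0<\delta<1/5$ such that for every fixed $r\ge2$ and all large $g$ the following holds, with $L=\lceil g^\delta\rceil$. There are a connected Schreier graph $H$ with $r$ generators, $2^{O(g)}$ vertices and girth at least $g$, and a $1$-Lipschitz map $f$ from $H$ to a Hilbert space, such that $\|f(u)-f(v)\|\ge L^{1/3}$ whenever $d_H(u,v)>L$.
\end{lem}

\begin{proof}
Apply Theorem~\ref{thm:local} with $\eps=\delta/10$, and then Lemma~\ref{lem:check}. The resulting graph $G'$ has $2^{O(g)}$ vertices, and $|\Theta(e)|\le L^{1/5}$ for every edge. Apply Theorem~\ref{thm:sketch} to its tile system, with $L\le m\le L^{O(1)}$. We get $M\le L^{O(1)}$ with an absolute exponent, so we can choose $\delta$ so that $M\le g$.

Consider the cover of $G'$ on $V(G')\times\F_2^M$ in which crossing an edge $e$ adds $\sigma(\Theta(e))$ to the second coordinate. Let $H$ be one of its components. It has the required size and girth. Put
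$$D\big((u,y),(v,y')\big)=|\tok(u)+\tok(v)|+\|y+y'\| .$$
A tile has at most five ports and its sketch has norm at most $2$, so $D\le7L^{1/5}$ on every edge.

Suppose that two vertices $(u,y),(v,y')$ of $H$ have $D\le L/2$. Join them by any walk, let $P_0$ be its projection to $G'$, and put $z=\Theta(P_0)$. Then $\sigma(z)=y+y'$ and $\partial z=\tok(u)+\tok(v)$. Theorem~\ref{thm:sketch} gives a set $z'$ of at most $L$ tiles with the same values of $\sigma$ and $\partial$. By Lemma~\ref{lem:check}, $z'=\Theta(P)$ for a walk $P$ from $u$ to $v$ of length at most $L$. The lift of $P$ that starts at $(u,y)$ ends at $(v,y+\sigma(z'))=(v,y')$. So the two vertices are at distance at most $L$ in $H$.

Since $D$ is a weighted Hamming distance, $\sqrt D$ is a Euclidean distance. Let $f$ realize $\sqrt{D/(7L^{1/5})}$. Then $f$ is $1$-Lipschitz, and it separates vertices at distance more than $L$ by at least $L^{2/5}/\sqrt{14}\ge L^{1/3}$.
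\end{proof}

\subsection{Reducing the diameter}

We have bounded the size of $H$ but not its diameter. To bound the diameter we rewire a very sparse set of edges.

\begin{lem}\label{lem:rewire}
Fix $k\ge3$. Let $g$ be large, and let $1\le R\le L\le g/100$, with $L$ an integer. Let $H$ be a connected $k$-regular graph with $2^{O(g)}$ vertices and girth at least $g$. Suppose that a $1$-Lipschitz map $f$ from $H$ to a Hilbert space satisfies $\|f(u)-f(v)\|\ge R$ whenever $d_H(u,v)>L$. Then there is a connected $k$-regular graph $G$ of girth at least $\lfloor g/20\rfloor$ and diameter $O(g)$ with $c_2(G)=O(L+g/R)$.
\end{lem}

\begin{proof}
Put $h=\lfloor g/20\rfloor$. Choose a maximal set of edges whose pairwise distances are at least $h$. Let $Z$ be the set of their endpoints, and let $H^-$ be obtained by deleting these edges. In $H^-$, distinct points of $Z$ are at distance at least $h$, and every vertex is within distance $h$ of $Z$. So adding any perfect matching on $Z$ to $H^-$ gives a $k$-regular graph $G$ of girth at least $h$.

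We choose the matching as follows, measuring distances in $H^-$. The vertices outside $Z$ have degree $k$, and those in $Z$ have degree $k-1$ and are not adjacent. Hence every ball of radius $g/4$ has at least $(k-1)^{\lfloor g/8\rfloor}$ vertices. A ball of radius $h$ has at most $3(k-1)^h$ vertices. It follows that every ball of radius $g/4+h$ contains at least $2\Delta$ points of $Z$, where $\Delta=\lfloor2^{g/15}\rfloor$.

Take a maximal set of {\em centers} whose pairwise distances are at least $g$, and index them by $\Z_b$. The balls of radius $g/4+h$ around them are disjoint. Consider the de Bruijn-type digraph with the arcs $i\to\Delta i+j$, for $i\in\Z_b$ and $0\le j<\Delta$. All its in-degrees and out-degrees equal $\Delta$, and its diameter is at most $\lceil\log_\Delta b\rceil=O(1)$. For each arc, match an unused point of $Z$ in the ball of its tail to an unused point in the ball of its head. Match the remaining points arbitrarily. Every vertex is within distance $g$ of a center, so $G$ has diameter $O(g)$.

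It remains to embed $G$. Let $\zeta(v)$ be the distance from $v$ to $Z$, which is the same in $H$ and in $G$. If $\zeta(v)<2L$, then the nearest point of $Z$ is unique, because $4L<h$. In this case let $\mu(v)$ be the matching edge at that point. The Gaussian kernel is positive semidefinite on Hilbert space~\cite{Sch38}, so there are unit vectors $\phi(v)$ with $\langle\phi(u),\phi(v)\rangle=\exp(-\|f(u)-f(v)\|^2/R^2)$. Define
$$F(v)=\min\{\zeta(v),R\}\,\phi(v)\ \oplus\ \max\{2L-\zeta(v),0\}\,e_{\mu(v)}\ \oplus\ e_v ,$$
where the vectors $e_\mu$ and $e_v$ are orthonormal. Along an edge of $H^-$ the three parts change by at most $1+\sqrt2$, $1$ and $\sqrt2$, respectively. Along a matching edge only the third part changes. So $F$ is $3$-Lipschitz on $G$, and it separates distinct vertices by at least $1$.

Now suppose that $d_G(u,v)>3L$. If $\zeta(u)\le L$, then either $\zeta(v)\ge2L$ or $\mu(v)\ne\mu(u)$, so the second parts differ by at least $L\ge R$. The case $\zeta(v)\le L$ is symmetric. Otherwise, every path of length at most $L$ from $u$ in $H$ avoids $Z$, and so it is a path in $G$. Hence $d_H(u,v)>L$, and the first parts differ by at least $R\sqrt{2-2/e}\ge R$. Altogether, $c_2(G)\le3\max\{3L,\mathrm{diam}(G)/R\}$.
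\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:scale} with $r=k-1$ and with $20g$ in place of $g$. Split each vertex into two adjacent vertices, one of which receives its $k-1$ incoming edges and the other its $k-1$ outgoing edges, and give both the old value of $f$. The new graph is connected and $k$-regular, with $2^{O(g)}$ vertices and girth at least $20g$. The map $f$ is still $1$-Lipschitz, and it separates vertices at distance more than $2L+1$ by at least $L^{1/3}$. Lemma~\ref{lem:rewire} now gives a connected $k$-regular graph $G$ of girth at least $g$ and diameter $O(g)$ with
$$c_2(G)=O\big(g^\delta+g^{1-\delta/3}\big)=O\big(g^{1-\delta/3}\big).$$
The theorem follows with $c=\delta/3$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AS98} S.~Arora and S.~Safra. Probabilistic checking of proofs: a new characterization of NP. {\em J. ACM} 45, 1998.

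\bibitem{AGS12} G.~Arzhantseva, E.~Guentner and J.~\v{S}pakula. Coarse non-amenability and coarse embeddings. {\em Geom. Funct. Anal.} 22, 2012.

\bibitem{BGH15} B.~Barak, P.~Gopalan, J.~H{\aa}stad, R.~Meka, P.~Raghavendra and D.~Steurer. Making the long code shorter. {\em SIAM J. Comput.} 44, 2015.

\bibitem{BLMN05} Y.~Bartal, N.~Linial, M.~Mendel and A.~Naor. On metric Ramsey-type phenomena. {\em Ann. of Math.} 162, 2005.

\bibitem{BS06} E.~Ben-Sasson and M.~Sudan. Robust locally testable codes and products of codes. {\em Random Structures Algorithms} 28, 2006.

\bibitem{BKSSZ10} A.~Bhattacharyya, S.~Kopparty, G.~Schoenebeck, M.~Sudan and D.~Zuckerman. Optimal testing of Reed--Muller codes. In {\em Proc. FOCS}, 2010.

\bibitem{BEGKN94} M.~Blum, W.~Evans, P.~Gemmell, S.~Kannan and M.~Naor. Checking the correctness of memories. {\em Algorithmica} 12, 1994.

\bibitem{Bou85} J.~Bourgain. On Lipschitz embedding of finite metric spaces in Hilbert space. {\em Israel J. Math.} 52, 1985.

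\bibitem{DKRS03} I.~Dinur, G.~Kindler, R.~Raz and S.~Safra. Approximating CVP to within almost-polynomial factors is NP-hard. {\em Combinatorica} 23, 2003.

\bibitem{GVZ14} P.~Gopalan, S.~Vadhan and Y.~Zhou. Locally testable codes and Cayley graphs. In {\em Proc. ITCS}, 2014.

\bibitem{KT22} I.~Kalev and A.~Ta-Shma. Unbalanced expanders from multiplicity codes. In {\em Proc. RANDOM}, 2022.

\bibitem{Lin02} N.~Linial. Finite metric spaces---combinatorics, geometry and algorithms. In {\em Proc. ICM}, Vol.~III, 2002.

\bibitem{LLR95} N.~Linial, E.~London and Y.~Rabinovich. The geometry of graphs and some of its algorithmic applications. {\em Combinatorica} 15, 1995.

\bibitem{LMN02} N.~Linial, A.~Magen and A.~Naor. Girth and Euclidean distortion. {\em Geom. Funct. Anal.} 12, 2002.

\bibitem{Mar82} G.~A.~Margulis. Explicit constructions of graphs without short cycles and low density codes. {\em Combinatorica} 2, 1982.

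\bibitem{Mer87} R.~C.~Merkle. A digital signature based on a conventional encryption function. In {\em Proc. CRYPTO}, 1987.

\bibitem{MS18} G.~Moshkovitz and A.~Shapira. Decomposing a graph into expanding subgraphs. {\em Random Structures Algorithms} 52, 2018.

\bibitem{Ost12} M.~I.~Ostrovskii. Low-distortion embeddings of graphs with large girth. {\em J. Funct. Anal.} 262, 2012.

\bibitem{San47} I.~N.~Sanov. A property of a representation of a free group. {\em Doklady Akad. Nauk SSSR} 57, 1947.

\bibitem{Sch38} I.~J.~Schoenberg. Metric spaces and positive definite functions. {\em Trans. Amer. Math. Soc.} 44, 1938.

\bibitem{Sie04} A.~Siegel. On universal classes of extremely random constant-time hash functions. {\em SIAM J. Comput.} 33, 2004.

\bibitem{Vid15} M.~Viderman. A combination of testability and decodability by tensor products. {\em Random Structures Algorithms} 46, 2015.

\end{thebibliography}

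\end{document}
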